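\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\Hd}{\mathcal H}
\newcommand{\Pd}{\mathcal P}
\newcommand{\PP}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent\underline{\textbf{#1:}}}

\begin{document}

\title[Defect measures without monotonicity]{Parabolic defect measures without a monotonicity formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

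\begin{abstract}
We prove small energy regularity, in every dimension and for every closed target, for flows of harmonic maps in which the time derivative is multiplied by a positive, not necessarily symmetric, matrix. The constraint may be imposed on a free boundary or in the whole domain. The theory of parabolic defect measures has rested on Struwe's monotonicity formula, which is not available for these flows. We obtain global weak solutions that are smooth off a closed set of parabolic codimension two, and we show that the defect measures of the Ginzburg--Landau approximations are rectifiable. In particular, the Landau--Lifshitz--Gilbert equation has global partially regular solutions in all dimensions. This was previously known in dimensions at most four.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N\subset\R^L$ be a closed submanifold. Eells and Sampson \cite{ES} introduced the heat flow of harmonic maps into $N$ and proved that it stays smooth if $N$ has non-positive curvature. For general targets singularities occur. Struwe \cite{St1} found a monotonicity formula for the flow, and Chen and Struwe \cite{CS} used it to construct global weak solutions which are smooth off a closed set of parabolic codimension two. These solutions are limits of Ginzburg--Landau approximations. The energy lost in the limit is recorded by a defect measure, which was analysed by Lin and Wang \cite{LW1,LW3}, following Lin's work \cite{Lin} on the elliptic problem.

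There is a parallel theory for maps with free boundary, going back to \cite{Ham,St2,CL}. If the ambient space is Euclidean and only the boundary values are required to lie on $N$, the stationary maps are the harmonic extensions of the half-harmonic maps of Da Lio and Rivi\`ere \cite{DR,MS}. Hyder, Segatti, Sire and Wang \cite{HSSW} proved partial regularity for the corresponding flow
\[
(\partial_t-\Delta)^{1/2}u\perp T_uN
\]
by penalizing the constraint on the boundary. Das, Hyder and Sire \cite{DHS} recently began the study of its defect measures. See also \cite{DHSW} for other powers of the heat operator.

In higher dimensions, the regularity theory for general targets depends on Struwe's formula. Indeed, the authors of \cite{HSSW} explain that they chose their flow because it has such a formula, and the blow up analysis of \cite{DHS} uses it throughout. The formula carries smallness of the energy from one scale to all smaller scales. It is, however, destroyed by very small changes in the dynamics, even when the energy and its critical points stay the same.

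The best known example is the Landau--Lifshitz--Gilbert equation
\begin{equation}\label{LLG}
a\,\partial_tu+b\,u\times\partial_tu=\Delta u+|\nabla u|^2u,\qquad u:\R^n\times(0,\infty)\to\mathbb S^2,\quad a>0,\ b\in\R .
\end{equation}
Global weak solutions exist \cite{AS,GH}. When $b\neq0$, Struwe's formula is replaced by an elliptic monotonicity inequality on time slices, in which $\partial_tu\in L^2$ is a forcing term. This term is subcritical or critical exactly when $n\le4$. In that range, Moser \cite{Mo} proved partial regularity of stationary solutions, and Melcher \cite{Me1} (for $n=3$) and Wang \cite{Wa} constructed partially regular solutions. For $n\ge5$ there are well-posedness results for data that are small in critical spaces \cite{Me2,LLW}, but to our knowledge partial regularity has remained open.

We show here that the parabolic monotonicity formula is not needed, in any dimension, either at a free boundary or in the interior.

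\subsection{The Set Up}

Let $n\ge2$, and write $X=(x,y)\in\R^{n-1}\times\R$. Fix a smooth, globally Lipschitz function $\M:\R^L\to\R^{L\times L}$ such that, for some $\alpha>0$,
\begin{equation}\label{coercive}
\M(q)\xi\cdot\xi\ge\alpha|\xi|^2,\qquad |\M(q)\xi|\le\alpha^{-1}|\xi|\qquad\text{for all }q,\xi\in\R^L .
\end{equation}
We do not assume that $\M$ is symmetric. The \emph{boundary case} is the flow
\begin{equation}\label{FB}
\begin{cases}
\M(U)\partial_tU=\Delta U&\text{in }\R^n_+\times(0,\infty),\\
U\in N,\quad \partial_yU\perp T_UN&\text{on }\partial\R^n_+\times(0,\infty),
\end{cases}
\end{equation}
and the \emph{interior case} is the flow
\begin{equation}\label{LL}
U\in N,\qquad \M(U)\partial_tU-\Delta U\perp T_UN\qquad\text{in }\R^n\times(0,\infty).
\end{equation}
For $\M=I$ these are the flow of \cite{HSSW,DHS} and the classical heat flow. For $\R^L=\mathbb C^k$ and $\M=a+ib$, problem \eqref{FB} is a damped Schr\"odinger flow with free boundary. Equation \eqref{LLG} is \eqref{LL} with $\M(q)\xi=a\xi+b\,q\times\xi$ near $\mathbb S^2$. Its analogue for any closed almost Hermitian target is included in the same way.

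If one repeats Struwe's computation for these flows, the perfect square in his formula becomes
\[
\big(\M(U)\partial_tU+W\big)\cdot\big(\partial_tU+W\big),\qquad W=\frac{(X\cdot\nabla)U}{2t},
\]
and this has no sign.

Fix $\delta_N>0$ such that the nearest point projection $\Pi$ onto $N$ is smooth within distance $2\delta_N$ of $N$. As in \cite{DHS}, let $F:\R^L\to[0,\infty)$ be smooth, equal to $\dist^2(\cdot,N)$ within distance $\delta_N$ of $N$, positive off $N$, and constant outside a compact set. In the boundary case we extend maps evenly across $H=\{y=0\}$. Set
\[
\sigma=2\Hd^{n-1}\lfloor H\quad\text{(boundary case)},\qquad \sigma=\mathcal L^n\quad\text{(interior case)}.
\]
Both Ginzburg--Landau approximations then take the form
\begin{equation}\label{GL}
\M(U)\partial_tU-\Delta U+\kappa\,\nabla F(U)\,\sigma=0,
\end{equation}
where $\kappa$ is the parameter called $\eps^{-2}$ in \cite{DHS}. The energy measure and the stress tensor of $U$ are
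\begin{align*}
\mu_U&=\tfrac12|\nabla U|^2\,dX\,dt+\kappa F(U)\,d\sigma\,dt,\\
T_U&=\big(\tfrac12|\nabla U|^2I-\nabla U\otimes\nabla U\big)\,dX\,dt+\kappa F(U)\,I_\sigma\,d\sigma\,dt .
\end{align*}
Here $I_\sigma$ is the projection onto the directions tangent to $\spt\sigma$. For every unit vector $\omega$,
\begin{equation}\label{trace}
\tr T_U\ge(n-2)\mu_U,\qquad T_U(\omega,\omega)\le\mu_U,\qquad |T_U|\le C\mu_U .
\end{equation}

\begin{defn}\label{def:sol}
A \emph{solution with parameter} $\kappa\in(0,\infty)$ in an open set $Q\subset\R^n\times\R$ is a map $U\in H^1_\loc(Q;\R^L)$ such that
\begin{align}
&\iint\big(\M(U)\partial_tU\cdot\Phi+\nabla U:\nabla\Phi\big)+\kappa\iint\nabla F(U)\cdot\Phi\,d\sigma\,dt=0,\label{S1}\\
&\int\partial_t\varphi\,d\mu_U=\iint\big(\varphi\,\M(U)\partial_tU\cdot\partial_tU+\partial_tU\cdot(\nabla\varphi\cdot\nabla)U\big),\label{S2}\\
&\int\nabla\xi:dT_U=\iint\M(U)\partial_tU\cdot(\xi\cdot\nabla)U\label{S3}
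\end{align}
for all $\Phi\in L^2_tH^1_X$ with compact support in $Q$, all $\varphi\in C_c^\infty(Q)$ and all $\xi\in C_c^\infty(Q;\R^n)$.

A \emph{solution with parameter} $\kappa=\infty$ is a continuous map $U\in H^1_\loc(Q;\R^L)$, with values in $N$ on $\spt\sigma$, which satisfies the same identities without the terms containing $\kappa$. In this case \eqref{S1} is required only when $\Phi\in T_UN$ holds $d\sigma\,dt$-a.e.
\end{defn}

In this definition $H$ may be any hyperplane $\{y=h\}$. The class of solutions is then invariant under the rescalings $U(X_0+rX,t_0+r^2t)$. These replace $\kappa$ by $\kappa r$ in the boundary case and by $\kappa r^2$ in the interior case. Smooth solutions of \eqref{FB} and \eqref{LL} are solutions with $\kappa=\infty$.

A \emph{weak solution} of \eqref{FB} or \eqref{LL} is a map $U\in H^1_\loc$, even in the boundary case, such that $U\in N$ holds $d\sigma\,dt$-a.e.\ and
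\begin{equation}\label{weak}
\iint\big(\M(U)\partial_tU\cdot\Psi+\nabla U:\nabla\Psi\big)=0
\end{equation}
for all bounded, compactly supported $\Psi\in L^2_tH^1_X$ with $\Psi\in T_UN$ $d\sigma\,dt$-a.e.

\subsection{Main Results}

Let $P_r(Z)$ be the parabolic cylinder of radius $r$ centered at $Z=(X,t)$, and let $d$ be the parabolic distance. We use the two scale invariant quantities
\[
\theta(Z,r)=r^{-n}\mu_U(P_r(Z)),\qquad \phi(Z,r)=r^{2-n}\iint_{P_r(Z)}|\partial_tU|^2 .
\]
All results hold in both the boundary case and the interior case. The main one is a local estimate that is uniform in $\kappa$.

\begin{thm}[Small energy regularity]\label{thm:eps}
There are $\eps_0>0$ and $C$, depending only on $n$, $F$ and $\M$, with the following property. Let $U$ be a solution in $P_R(Z_0)$ with any parameter $\kappa\in(0,\infty]$, and suppose $\theta(Z_0,R)\le\eps_0$. Then for $Z,Z'\in P_{R/2}(Z_0)$ and $r\le R/2$,
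\[
\theta(Z,r)\le C\Big(\frac rR\Big)^{1/2}\theta(Z_0,R),\qquad
|U(Z)-U(Z')|\le C\Big(\frac{d(Z,Z')}R\Big)^{1/4}\theta(Z_0,R)^{1/2}.
\]
\end{thm}

Next, consider solutions $U_j$ in $\R^n\times(0,\infty)$, even in the boundary case, with finite parameters $\kappa_j\to\infty$. Assume that for a.e.\ $t$
\begin{equation}\label{energy}
\frac12\int|\nabla U_j(t)|^2+\kappa_j\int F(U_j(t))\,d\sigma+\alpha\int_0^t\!\!\int|\partial_tU_j|^2\le E_0 ,
\end{equation}
and that
\[
U_j\rightharpoonup U\ \text{ in }H^1_\loc,\qquad \mu_{U_j}\overset{*}{\rightharpoonup}\mu=\tfrac12|\nabla U|^2\,dX\,dt+\nu .
\]
The measure $\nu\ge0$ is the \emph{defect measure}. The \emph{concentration set} and its time slices are
\[
\Sigma=\big\{Z=(X,t):\ t>0,\ \mu\big(\overline{P_r(Z)}\big)\ge\eps_0r^n\text{ for all }0<r<\sqrt t\big\},\qquad \Sigma^t=\{X:(X,t)\in\Sigma\}.
\]

\begin{thm}\label{thm:defect}
In this situation the following hold.
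\begin{enumerate}
\item $\Sigma$ is closed in $\R^n\times(0,\infty)$. For all $T,t>0$,
\[
\Pd^n(\Sigma\cap\{t\le T\})\le CE_0T,\qquad \Hd^{n-2}(\Sigma^t)\le CE_0 .
\]
If $n\ge3$, then $\Sigma^t=\emptyset$ for $t>CE_0^{2/(n-2)}$.
\item $U$ is a weak solution, it is smooth off $\Sigma$, and $\Sigma=\spt\nu\cup\operatorname{sing}U$.
\item $\nu=\nu^t\,dt$. For a.e.\ $t$ the set $\Sigma^t$ is $(n-2)$-rectifiable and
\[
\nu^t=\Theta^t\,\Hd^{n-2}\lfloor\Sigma^t,\qquad \Theta^t\ge c>0 .
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:exist}
Let $U_0\in H^1_\loc(\R^n;\R^L)$ have finite energy $E_0=\frac12\int|\nabla U_0|^2$, take values in $N$ $\sigma$-a.e., and be even in the boundary case. Then there is a global weak solution with initial value $U_0$ which satisfies the energy inequality and is smooth off a set $\Sigma$ as in Theorem \ref{thm:defect}\,(1).
\end{thm}

The estimate also yields finite time singularities, by the argument of Chen and Ding \cite{CD}. A continuous map $\spt\sigma\to N$ with a limit at infinity defines a class in $\pi_{n-1}(N)$ in the boundary case, and in $\pi_n(N)$ in the interior case.

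\begin{thm}\label{thm:blowup}
Let $n\ge3$, $p\in N$ and $k>n/2+2$. Let $U$ be a smooth solution of \eqref{FB} or \eqref{LL} on $[0,T)$ with $U-p\in C^1([0,T);H^k)$ and initial energy $E_0$. If the homotopy class of $U(0)$ is non-trivial, then $T\le CE_0^{2/(n-2)}$.
\end{thm}

Smooth solutions of \eqref{LLG} exist for a short time \cite{Me2}, and $\pi_n(\mathbb S^2)\ne0$ for all $n\ge2$ \cite{IMW}. Hence we obtain the following.

\begin{cor}
In every dimension $n\ge2$ and for all initial data of finite energy, equation \eqref{LLG} has a global weak solution which is smooth off a closed set of locally finite $\Pd^n$ measure. For every $n\ge3$, some smooth data of finite energy blow up in finite time.
\end{cor}

For $n=3,4$ the blow up is due to Ding and Wang \cite{DW}. For $\M=I$, Theorem \ref{thm:exist} is the result of \cite{CS} and \cite{HSSW}, and the interior case of Theorem \ref{thm:defect} is due to Lin and Wang. For general $N$ and $\M$ in high dimensions, we know of no earlier proof even that weak solutions exist.

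We briefly describe the proof of Theorem \ref{thm:eps}. The error in the time-slice inequality of \cite{Mo,Me1,Wa} is $\int\phi^{1/2}\,ds/s$. In high dimensions it cannot be controlled at every point. A covering argument, of the kind used for varifolds in \cite{All,Si}, controls it at \emph{most} points with respect to the energy measure.

Suppose now that $U$ oscillates on a cylinder of small energy, and take a smallest such cylinder. By linearizing the equation, we show that a definite fraction of the energy lies on much smaller cylinders on which $U$ still oscillates. One of these is centered at a point where the error is controlled, so its energy is again small. Repeating this, we reach a scale at which the potential is negligible, and there oscillation with small energy is impossible. A guiding analogy is that a small Brakke flow must vanish quickly, which follows from the Michael--Simon inequality \cite{MiS} and the dissipation of area alone. The linearization is a blow up argument in the tradition of \cite{Ev}.

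Three limitations should be stated. We work on flat domains. Theorem \ref{thm:eps} concerns penalized solutions and continuous solutions, not arbitrary weak solutions. Finally, the method does not apply to the flow $\partial_tu+(-\Delta)^{1/2}u\perp T_uN$. There the right side of \eqref{S3} involves the boundary values of $\nabla U$, which the energy does not control.

\subsection{Notations and Conventions}
\begin{itemize}
\item $d(Z,Z')=\max\{|X-X'|,|t-t'|^{1/2}\}$, $P_r(Z)=\{Z':d(Z,Z')<r\}$ and $P_r=P_r(0)$. The Hausdorff measures for $d$ are denoted by $\Pd^s$.
\item $\nabla$ is the spatial gradient, $\iint$ without a measure refers to $dX\,dt$, and $\osc$ is the essential oscillation. In the boundary case, ``smooth'' means smooth up to $H$ from each side.
\item Constants depend only on $n$, $F$ and $\M$ unless other arguments are shown. They never depend on $\kappa$.
\item Since $F\ge0$ has bounded Hessian, $|\nabla F|\le C\sqrt F$ and $\sqrt F$ is Lipschitz.
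\item For $q$ near $N$, $\PP(q)$ is the orthogonal projection onto $T_{\Pi q}N$. We put $Y(q)=\beta(q)\PP(q)$, where $\beta$ is a cut-off function equal to $1$ near $N$ and supported within distance $\delta_N$ of $N$. Thus $Y(q)\xi\perp\nabla F(q)$ for all $q,\xi\in\R^L$.
\item For $p,q$ within distance $\delta_N$ of $N$ we put
\[
\mathcal R(q,p)=(q-\Pi q)-(p-\Pi p)+\PP(q)(\Pi q-\Pi p).
\]
Then $\mathcal R(p,p)=0$. If $p\in N$, then
\begin{equation}\label{radial}
D_q\mathcal R(p,p)=I,\qquad \mathcal R(q,p)\cdot\nabla F(q)=2F(q),\qquad \mathcal R(q,p)\in T_qN\ \text{ for }q\in N .
\end{equation}
We fix $\delta\in(0,\delta_N/2)$ such that $|D_q\mathcal R(q,p)-I|\le\frac12$ whenever $p\in N$ and $|q-p|\le2\delta$.
\end{itemize}

\section{Preliminary Results and Regularity Estimates}

\begin{lem}[Penalized solutions]\label{lem:GL}
Let $U_0$ be as in Theorem \ref{thm:exist} and let $\kappa<\infty$. There is a solution with parameter $\kappa$ in $\R^n\times(0,\infty)$, even in the boundary case, which has initial value $U_0$ and satisfies \eqref{energy}.
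\end{lem}

\begin{proof}
Choose finite dimensional spaces $V_1\subset V_2\subset\cdots$ of $C_c^\infty$ maps whose union is dense in $H^1$. In the boundary case use even maps, and the even part of $H^1$. We look for $U^k(t)\in U_0+V_k$, with $U^k(0)=U_0$, which satisfies \eqref{GL} when tested against $V_k$. By \eqref{coercive} this system can be solved for $\partial_tU^k$. Testing with $\partial_tU^k$ gives \eqref{energy}, so $U^k$ exists for all time. A subsequence converges weakly in $H^1_\loc$, and strongly in $L^2_\loc(dX\,dt)$ and $L^2_\loc(d\sigma\,dt)$. The limit $U$ satisfies \eqref{S1} and \eqref{energy}.

To prove \eqref{S2}, write $\delta_hU=U(t+h)-U(t)$. Add the equations at times $t$ and $t+h$ and test with $\varphi\,\delta_hU/(2h)$. We have
\begin{align*}
\tfrac12\big(\nabla U(t+h)+\nabla U(t)\big):\nabla\delta_hU&=\delta_h\big(\tfrac12|\nabla U|^2\big),\\
\tfrac12\big(\nabla F(U(t+h))+\nabla F(U(t))\big)\cdot\delta_hU&=\delta_hF(U)+O(|\delta_hU|^2).
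\end{align*}
By the trace inequality, with all norms taken over a neighborhood of $\spt\varphi$,
\[
h^{-1}\|\delta_hU\|_{L^2(d\sigma dt)}^2\le Ch^{-1}\|\delta_hU\|_{L^2}\|\delta_hU\|_{L^2_tH^1_X}\to0 .
\]
So \eqref{S2} follows as $h\to0$.

For a.e.\ $t$, elliptic regularity gives $U(t)\in H^2_\loc$. In the boundary case this holds up to $H$ from each side, since $\partial_yU|_{y=0^+}=\kappa\nabla F(U)\in H^{1/2}_\loc$. Multiplying the equation by $(\xi\cdot\nabla)U$ gives \eqref{S3}, provided $\xi$ is tangent to $\spt\sigma$. In the boundary case $U$ is even, so both sides of \eqref{S3} are unchanged if $\xi$ is averaged with its reflection in $H$. The averaged field is tangent to $H$, so \eqref{S3} holds for all $\xi$.
\end{proof}

\begin{lem}[Local energy inequality]\label{lem:lei}
If $U$ is a solution in $P_{\gamma r}(Z)$ with $\gamma>1$, then
\[
\phi(Z,r)+r^{-n-2}\iint_{P_r(Z)}|U-U_{P_r(Z)}|^2\le C(\gamma)\,\theta(Z,\gamma r),
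\]
where $U_{P_r(Z)}$ is the mean value.
\end{lem}

\begin{proof}
Take $\varphi=\zeta^2$ in \eqref{S2}, with $\zeta$ a cut-off function, and use \eqref{coercive} and Young's inequality. This bounds $\phi$. The second term is then bounded by Poincar\'e's inequality.
\end{proof}

\begin{lem}[Monotonicity with an error]\label{lem:mono}
If $U$ is a solution in $P_R(Z_0)$ and $0<r\le R$, then
\[
\theta(Z_0,r)\le C_1\big(\theta(Z_0,R)+J^2\big),\qquad J=\int_r^R\phi(Z_0,s)^{1/2}\,\frac{ds}s ,
\]
with a constant $C_1\ge1$.
\end{lem}

\begin{proof}
Take $Z_0=0$ and omit it from the notation. We may assume that the right side is finite. Let $\chi$ be smooth and non-increasing on $[0,\infty)$, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. Put $\psi(\tau)=\chi(|\tau|)$, $\varrho=|X|/s$, $\tau=t/s^2$ and
\[
\vartheta(s)=s^{-n}\int\chi(\varrho)\psi(\tau)\,d\mu_U .
\]
Then $2^{-n}\theta(s/2)\le\vartheta(s)\le\theta(s)$. Since $-2\tau\psi'=2\psi-2(\tau\psi)'$,
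\[
s\vartheta'(s)=-s^{-n}\int\psi\big((n-2)\chi+\varrho\chi'\big)\,d\mu_U-2s^{-n}\int\chi\,(\tau\psi)'\,d\mu_U .
\]
Let $\xi=\psi\chi X$ and $\omega=X/|X|$. By \eqref{trace} and $\chi'\le0$,
\[
\nabla\xi:T_U=\psi\big(\chi\tr T_U+\varrho\chi'\,T_U(\omega,\omega)\big)\ge\psi\big((n-2)\chi+\varrho\chi'\big)\mu_U .
\]
We estimate the first integral by \eqref{S3} with this $\xi$, and the second by \eqref{S2} with $\varphi=s^2\chi\tau\psi$. The Cauchy--Schwarz inequality gives
\[
s\vartheta'(s)\ge-C\big(\phi(s)+\phi(s)^{1/2}\theta(s)^{1/2}\big).
\]
Let $\Theta=\sup_{[r,R]}\theta$. We have $\phi(s)\le2^{n-2}\phi(s')$ for $s\le s'\le2s$. Hence $\phi^{1/2}\le CJ$ on $[r,R/2]$. For $s\in[r,R/4]$, integration from $2s$ to $R/2$ now gives
\[
\theta(s)\le C\theta(R)+CJ^2+CJ\Theta^{1/2}.
\]
The same bound is trivial for $s\in[R/4,R]$. Take the supremum over $s$ and absorb the last term.
\end{proof}

The next lemma shows that the error $J$ is under control at most points, as measured by the energy.

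\begin{lem}[Exceptional points]\label{lem:cover}
Let $U$ be a solution in $P_4$ and $A\ge1$. Let $\mathcal B_A$ be the set of $Z\in P_2$ such that $\phi(Z,s)>As\,\phi(0,3)$ for some $s\in(0,1]$. Then
\[
\mu_U(\mathcal B_A)\le CA^{-1/(n-1)}\mu_U(P_4).
\]
\end{lem}

\begin{proof}
We may assume that $A$ is large and $0<\phi(0,3)<\infty$. For $Z\in\mathcal B_A$, let $s_Z$ be the supremum of the radii $s$ as in the statement. Then
\begin{equation}\label{stop}
\iint_{P_{s_Z}(Z)}|\partial_tU|^2\ge3^{2-n}A\,s_Z^{\,n-1}\iint_{P_3}|\partial_tU|^2 .
\end{equation}
Hence $s_Z\le CA^{-1/(n-1)}\le\frac15$. For $s_Z<s\le1$ we have $\phi(Z,s)\le As\,\phi(0,3)$. So Lemmas \ref{lem:mono} and \ref{lem:lei} give
\[
\theta(Z,5s_Z)\le C\mu_U(P_4)+CA\,\phi(0,3)\le CA\,\mu_U(P_4).
\]
By Vitali's lemma there are disjoint cylinders $P_{s_i}(Z_i)$, with $s_i=s_{Z_i}$, such that the cylinders $P_{5s_i}(Z_i)$ cover $\mathcal B_A$. Summing \eqref{stop} gives $\sum_is_i^{n-1}\le C/A$. Therefore
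\[
\mu_U(\mathcal B_A)\le CA\,\mu_U(P_4)\sum_is_i^n\le C\mu_U(P_4)\sup_is_i\le CA^{-1/(n-1)}\mu_U(P_4).\qedhere
\]
\end{proof}

\section{Blow Up Analysis}

Solutions of small energy are approximated by solutions of the following linear problem. Let $\M_0$ be a constant matrix satisfying \eqref{coercive}, let $E\subset\R^L$ be a subspace, and let $v^\perp$ be the component of $v$ orthogonal to $E$. For $k\in[0,\infty)$, we say that $v\in H^1(P_3)$ solves $(L_k)$ if
\[
\iint\big(\M_0\partial_tv\cdot\Phi+\nabla v:\nabla\Phi\big)+2k\iint v^\perp\cdot\Phi\,d\sigma\,dt=0
\]
for all compactly supported $\Phi\in L^2_tH^1_X$. Its energy measure is
\[
\lambda_v=\tfrac12|\nabla v|^2\,dX\,dt+k|v^\perp|^2\,d\sigma\,dt .
\]
For $k=\infty$ we omit the terms containing $k$, and require $v^\perp=0$ and $\Phi^\perp=0$ $d\sigma\,dt$-a.e. A decay estimate for $\lambda_v$, uniform in $k$, is proved in Proposition \ref{prop:linear}.

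\begin{prop}\label{prop:blow}
Let $U_j$ be solutions in $P_4$ with parameters $\kappa_j$, and let $\mu_{U_j}(P_4)\le e_j$, where $0<e_j\to0$. Along a subsequence, $\mu_{U_j}/e_j$ converges weakly* in $P_3$ to a measure $\mu_\infty$, and there is a measure $\lambda$ on $P_3$ such that:
\begin{enumerate}
\item $\lambda(P_s(Z))\le C_0s^{n+1}$ for $Z\in P_2$ and $s\le\frac12$;
\item if $\sup_j\kappa_j<\infty$, then $\mu_\infty=\lambda$;
\item $\mu_\infty\le2\lambda$ on each cylinder $P\subset P_3$ such that $\osc_PU_j\le\delta$ for infinitely many $j$.
\end{enumerate}
The constant $C_0$ does not depend on the sequence.
\end{prop}

\begin{proof}
We pass to subsequences without comment. In the boundary case, suppose first that the hyperplanes $H_j$ miss $P_3$. Then there is no potential in $P_3$, and we use Case 1 below with $\kappa_j=g=0$. Otherwise $H_j\to H=\{y=h\}$ with $|h|\le3$, and after translations tending to zero we may assume $H_j=H$. So we can suppose that $\sigma$ is fixed and that $P_{7/2}$ has $d\sigma\,dt$-measure at least $c>0$.

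Let $p_j$ be the mean of $U_j$ over $P_{7/2}$, and put $v_j=(U_j-p_j)/\sqrt{e_j}$. By Lemma \ref{lem:lei}, $\|v_j\|_{H^1(P_{7/2})}\le C$. Hence $v_j\to v$ weakly in $H^1$, and strongly in $L^2(dX\,dt)$ and $L^2(d\sigma\,dt)$. Since $\M$ is bounded and Lipschitz, $\M(U_j)$ converges boundedly a.e.\ to a constant matrix $\M_0$. Let $\kappa_j\to k\in[0,\infty]$.

\step{Case 1} $k=0$. The functions $g_j=(\kappa_jF(U_j)/e_j)^{1/2}$ are bounded in $L^2(d\sigma\,dt)$, and
\[
\kappa_j|\nabla F(U_j)|/\sqrt{e_j}\le C\sqrt{\kappa_j}\,g_j,\qquad
\big|g_j-(\kappa_jF(p_j)/e_j)^{1/2}\big|\le C\sqrt{\kappa_j}\,|v_j| .
\]
By the first inequality, $v$ solves $(L_0)$. By the second, $g_j$ converges in $L^2(d\sigma\,dt)$ to a constant $g\le C$. Test \eqref{S1} with $\varphi v_j/\sqrt{e_j}$ and $(L_0)$ with $\varphi v$. Comparing the results gives $\iint\varphi|\nabla v_j|^2\to\iint\varphi|\nabla v|^2$. Thus $\mu_\infty=\lambda:=\lambda_v+g^2\,d\sigma\,dt$.

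\medskip
If $k>0$, then $\iint F(U_j)\,d\sigma\,dt=O(e_j)$. As $\sqrt F$ is Lipschitz, this gives $\dist(p_j,N)=O(\sqrt{e_j})$. We replace $p_j$ by $\Pi p_j$, which changes $v_j$ by bounded constants. Let $p_j\to p\in N$ and $E=T_pN$. Then, in $L^2(d\sigma\,dt)$,
\begin{equation}\label{quad}
\sqrt{F(U_j)/e_j}\to|v^\perp|,\qquad \nabla F(U_j)/\sqrt{e_j}\to2v^\perp .
\end{equation}
Indeed, both expressions are bounded by $C|v_j|$ and converge a.e.

\step{Case 2} $0<k<\infty$. By \eqref{quad}, $v$ solves $(L_k)$. Testing as in Case 1 gives $\mu_\infty=\lambda:=\lambda_v$.

\step{Case 3} $k=\infty$. By \eqref{quad}, $v^\perp=0$ holds $d\sigma\,dt$-a.e. For $a\in E$ and $\varphi\in C_c^\infty(P_3)$, test \eqref{S1} with $\varphi\,Y(U_j)a/\sqrt{e_j}$. The potential term vanishes. The term in which $Y(U_j)$ is differentiated is at most
\[
C(\varphi,a)\,e_j^{-1/2}\iint|\nabla U_j|^2\to0 .
\]
Since $Y(U_j)a\to a$ boundedly a.e., the limit equation holds for $\Phi=\varphi a$. In the boundary case it also holds for all $\Phi$ supported off $H$. By density, $v$ solves $(L_\infty)$ in all of $P_3$. Set $\lambda=\lambda_v$.

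Let $P$ be as in (3). Since $U_j-p_j\to0$ in $L^2$, we have $|U_j-p_j|\le2\delta$ on $P$ for infinitely many $j$. For these $j$ put $w_j=\mathcal R(U_j,p_j)/\sqrt{e_j}$. Then $|w_j-v_j|\le C|U_j-p_j||v_j|$, so $w_j\to v$ in $L^2(P)$. Test \eqref{S1} with $\varphi w_j/\sqrt{e_j}$, where $0\le\varphi\in C_c^\infty(P)$. By \eqref{radial} and the choice of $\delta$,
\[
\frac1{e_j}\int\varphi\,d\mu_{U_j}\le-\iint\big(\varphi\,\M(U_j)\partial_tv_j+(\nabla\varphi\cdot\nabla)v_j\big)\cdot w_j .
\]
The right side converges to the same expression for $v$. By $(L_\infty)$ tested with $\varphi v$, that expression equals $\iint\varphi|\nabla v|^2=2\int\varphi\,d\lambda$. This proves (3).

In all three cases $\lambda_v(P_3)+\iint_{P_3}|\partial_tv|^2\le C$, so (1) follows from Proposition \ref{prop:linear}.
\end{proof}

\begin{prop}\label{prop:osc}
There is $\eps_1>0$ with the following property. Let $U$ be a solution in $P_4$ with $\mu_U(P_4)\le\eps_1$. Assume that $\osc_{P_4}U\le\delta$ or that $\kappa\le1$. Then
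\begin{align*}
\theta(Z,r)&\le Cr^{1/2}\mu_U(P_4)&&\text{for }Z\in P_2,\ r\le1,\\
|U(Z)-U(Z')|&\le C\,d(Z,Z')^{1/4}\mu_U(P_4)^{1/2}&&\text{for }Z,Z'\in P_1 .
\end{align*}
\end{prop}

\begin{proof}
We claim that for some fixed $\rho_0\in(0,\frac1{10})$, if $\mu_U(P_4)$ is small enough,
\[
\theta(0,4\rho_0)\le\rho_0^{1/2}\,\theta(0,4).
\]
If not, apply Proposition \ref{prop:blow} to a sequence of counterexamples, with $e_j=\mu_{U_j}(P_4)$. We get $\mu_\infty\le2\lambda$ on $P_3$. Hence
\[
\rho_0^{1/2}\le\rho_0^{-n}\mu_\infty(P_{5\rho_0})\le2C_05^{n+1}\rho_0,
\]
which is false for small $\rho_0$.

The alternative ``$\osc U\le\delta$ or $\kappa\le1$'' persists when we rescale to a smaller cylinder. So we can iterate the claim at each center $Z\in P_2$, starting from $P_1(Z)$. This gives the first estimate. The second follows from Lemma \ref{lem:lei} and Campanato's criterion.
\end{proof}

We call a cylinder $P$ \emph{rough} if $\osc_PU>\delta$.

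\begin{cor}\label{cor:rough}
Let $U$ be a solution in a neighborhood of $\overline{P_4}$.
\begin{enumerate}
\item There is $\eps_2>0$, independent of $U$, with the following property. The radii of the rough cylinders $P_r(Z)$ with $P_{4r}(Z)\subset P_4$ and $\theta(Z,4r)\le\eps_2$ are bounded below by a positive number, which may depend on $U$ and $\kappa$.
\item For each $\rho\in(0,1]$ there is $\eps(\rho)>0$ such that, if $P_1$ is rough and $\mu_U(P_4)\le\eps(\rho)$, then $P_\rho(Z)$ is rough for some $Z\in P_1$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) If $\kappa=\infty$, use the uniform continuity of $U$. If $\kappa<\infty$ and $r$ is small, the rescaled parameter is at most $1$. Proposition \ref{prop:osc} then gives $\osc_{P_r(Z)}U\le C\sqrt{\eps_2}\le\delta$.

(2) Otherwise Proposition \ref{prop:osc} applies on every $P_\rho(Z)$ with $Z\in P_1$. It gives $\osc_{P_{\rho/4}(Z)}U\le C(\rho)\sqrt{\eps(\rho)}$. A chain of at most $C\rho^{-2}$ such cylinders joins any two points of $P_1$. So $\osc_{P_1}U\le\delta$ if $\eps(\rho)$ is small.
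\end{proof}

\section{Small Energy Regularity in All Dimensions}

This section is devoted to the proof of Theorem \ref{thm:eps}. Let $\eps>0$. A solution in a neighborhood of $\overline{P_4}$ has \emph{property $(H_\eps)$} if
\begin{itemize}
\item $P_1$ is rough, and
\item every rough cylinder $P_r(Z)$ with $Z\in P_3$ and $r\le\frac14$ satisfies $\theta(Z,4r)\ge\eps$.
\end{itemize}
If $U$ has this property and $P_r(Z)$ is rough, with $Z\in P_2$ and $r\le\frac14$, then the rescaling of $U$ that takes $P_r(Z)$ to $P_1$ has it too.

The first lemma says that small rough cylinders carry a definite amount of energy. The essential point is that this amount does not depend on their radius.

\begin{lem}\label{lem:mass}
For every $K\ge1$ there is $c(K)>0$ such that the following holds for each $\rho\in(0,\frac14]$ and all $\eps\le\eps(K,\rho)$. If $U$ has property $(H_\eps)$ and $\mu_U(P_4)\le K\eps$, then the open set
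\[
S_\rho=\{Z\in P_2:\ P_\rho(Z)\text{ is rough}\}
\]
satisfies $\mu_U(S_\rho)\ge c(K)\eps$.
\end{lem}

\begin{proof}
Choose $s\in(0,\frac18]$ with $2C_03^{n+1}Ks\le\frac14$, and set $c(K)=s^n/2$. Suppose the statement fails for some $\rho$, along solutions $U_j$ and numbers $\eps_j\to0$. Apply Proposition \ref{prop:blow} with $e_j=K\eps_j$.

By Corollary \ref{cor:rough}\,(2), for large $j$ there is $Z_j\in P_1$ such that $P_{s/4}(Z_j)$ is rough for $U_j$. Property $(H_{\eps_j})$ gives $\mu_{U_j}(P_s(Z_j))\ge s^n\eps_j$. We may assume $Z_j\to Z_*$, and then
\begin{equation}\label{lower}
K\mu_\infty\big(\overline{P_{2s}(Z_*)}\big)\ge s^n .
\end{equation}

Cover $\overline{P_{2s}(Z_*)}$ by finitely many cylinders $Q_i\subset P_{3s}(Z_*)$ of radius $\min\{\rho/2,s\}$. Along a subsequence, each $Q_i$ is rough either for all $j$ or for no $j$. Let $O_1$ be the union of the cylinders of the first kind, and $O_2$ the union of the others.

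If $Q_i$ is rough and $Z\in Q_i$, then $P_\rho(Z)\supset Q_i$ is rough. So $O_1$ is contained in the set $S_\rho$ of every $U_j$. Since $O_1$ is open, $K\mu_\infty(O_1)\le c(K)=s^n/2$. On the other hand, Proposition \ref{prop:blow} gives
\[
K\mu_\infty(O_2)\le2K\lambda(P_{3s}(Z_*))\le2KC_0(3s)^{n+1}\le s^n/4 .
\]
These two bounds contradict \eqref{lower}.
\end{proof}

\begin{prop}[Descent]\label{prop:descent}
For every $K\ge1$ there is $A(K)\ge1$ such that the following holds for each $\rho\in(0,\frac14]$ and all $\eps\le\eps(K,\rho)$. If $U$ has property $(H_\eps)$ and $\mu_U(P_4)\le K\eps$, then there is $Z\in P_2$ such that $P_\rho(Z)$ is rough and
\[
\phi(Z,s)\le A(K)\,s\,\phi(0,3)\qquad\text{for all }s\in(0,1].
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:cover} we can choose $A=A(K)$ so that $\mu_U(\mathcal B_A)<c(K)\eps$. By Lemma \ref{lem:mass}, $S_\rho\setminus\mathcal B_A$ is then non-empty.
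\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
The main point is the following claim.

\step{Claim} There is $\eps>0$ such that, for every solution in a neighborhood of $\overline{P_4}$ with $\theta(0,4)<\eps$, the cylinder $P_1$ is not rough.

\medskip
We fix $\eps\le\eps_2$ in Step 2, and suppose that $U$ is a counterexample.

\step{Step 1} Reduction to property $(H_\eps)$.

Call $P_r(Z)$ \emph{faint} if it is rough and $\theta(Z,4r)<\eps$. Thus $P_1$ is faint. If $P_r(Z)$ is faint and there is a faint cylinder $P_{r'}(Z')$ with $Z'\in P_{3r}(Z)$ and $r'\le r/4$, we pass to it. Note that $P_{4r'}(Z')\subset P_{4r}(Z)$. By Corollary \ref{cor:rough}\,(1), this process stops. After rescaling the last cylinder to $P_1$, we may assume that $U$ has property $(H_\eps)$ and that $\mu_U(P_4)\le4^n\eps$.

\step{Step 2} The first descent and the choice of constants.

Apply Proposition \ref{prop:descent} with $K=4^n$ and a radius $r_1\le\frac14$ to be chosen. By Lemma \ref{lem:lei}, $\phi(0,3)\le C\eps$. So we obtain a rough cylinder $P_{r_1}(Z_1)$ with $\phi(Z_1,s)\le C\eps s$ for $s\le1$. By Lemma \ref{lem:mono} there is $K_1\ge1$, \emph{independent of $r_1$}, such that
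\begin{equation}\label{first}
\phi(Z_1,s)\le K_1\eps s,\qquad\theta(Z_1,s)\le K_1\eps\qquad\text{for all }s\le1 .
\end{equation}
Now define, in this order,
\[
K=4^nC_1(9^nK_1+1),\qquad \rho=\frac1{12A(K)},\qquad \Lambda=2\Big(\frac9\rho\Big)^{(n-2)/2}\log\frac1\rho .
\]
Choose $r_1\le\frac14$ with $3\Lambda^2K_1r_1\le1$. Finally choose
\[
\eps\le\min\{\eps(4^n,r_1),\ \eps(K,\rho),\ \eps_2/K\}.
\]

\step{Step 3} Iteration.

Put $r_k=\rho^{k-1}r_1$. We construct points $Z_k$ such that $P_{r_k}(Z_k)$ is rough, $Z_{k+1}\in P_{2r_k}(Z_k)$, and
\begin{equation}\label{induction}
\theta(Z_k,4r_k)\le4^{-n}K\eps,\qquad \phi_k:=\phi(Z_k,3r_k)\le4^{1-k}\phi_1 .
\end{equation}
For $k=1$ this follows from \eqref{first}.

Suppose that $Z_1,\dots,Z_k$ have been found. The rescaling of $U$ that takes $P_{r_k}(Z_k)$ to $P_1$ has property $(H_\eps)$, and its energy in $P_4$ is at most $K\eps$. Proposition \ref{prop:descent} gives $Z_{k+1}\in P_{2r_k}(Z_k)$ such that $P_{r_{k+1}}(Z_{k+1})$ is rough and
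\[
\phi_{k+1}\le3A(K)\rho\,\phi_k=\phi_k/4 .
\]

It remains to bound the energy at $Z=Z_{k+1}$. We apply Lemma \ref{lem:mono} only once, starting from the scale $r_1$, so that no constant accumulates. For $1\le i\le k$,
\[
d(Z,Z_i)<\frac{2r_i}{1-\rho}\le\frac83r_i .
\]
Hence $P_{r_i/3}(Z)\subset P_{3r_i}(Z_i)$, and
\[
\phi(Z,s)\le(9/\rho)^{n-2}\phi_i\qquad\text{for }r_{i+1}/3\le s\le r_i/3 .
\]
We have $\sum_i\phi_i^{1/2}\le2\phi_1^{1/2}$, and $\phi_1\le3K_1r_1\eps$ by \eqref{first}. Therefore
\[
\int_{r_{k+1}/3}^{r_1/3}\phi(Z,s)^{1/2}\,\frac{ds}s\le\Lambda\,\phi_1^{1/2}\le\sqrt\eps .
\]
Also $\theta(Z,r_1/3)\le9^n\theta(Z_1,3r_1)\le9^nK_1\eps$, and $4r_{k+1}\le r_1/3$ because $\rho\le\frac1{12}$. Lemma \ref{lem:mono} now yields
\[
\theta(Z_{k+1},4r_{k+1})\le C_1(9^nK_1+1)\eps=4^{-n}K\eps .
\]
This completes the induction.

The cylinders $P_{r_k}(Z_k)$ are rough, they satisfy $\theta(Z_k,4r_k)\le\eps_2$, and $r_k\to0$. This contradicts Corollary \ref{cor:rough}\,(1), and the claim is proved.

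\step{Step 4} Conclusion.

Let $Z\in P_{R/2}(Z_0)$. If $\eps_0$ is small, then $\theta(Z,R/4)\le4^n\eps_0<\eps$. By the claim, $P_{R/16}(Z)$ is not rough. Decreasing $\eps_0$ if necessary, we can apply Proposition \ref{prop:osc} on this cylinder. This gives both estimates of the theorem when $r$ and $d(Z,Z')$ are less than $R/64$. The remaining range follows by inclusion for the first estimate, and by a chain of cylinders for the second.
\end{proof}

\section{The Limit Flow and Its Defect Measure}

We shall use the following result of Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite[Section 3]{ADHR}.

\begin{lem}[\cite{ADHR}]\label{lem:ADHR}
Let $T$ be a matrix valued Radon measure on $\R^n$ whose divergence is a Radon measure. Suppose that $dT/d|T|$ has rank at least $\ell\ge1$ at $|T|$-a.e.\ point. Then $|T|\ll\Hd^\ell$, and the restriction of $|T|$ to the set where its upper $\ell$-dimensional density is positive is $\ell$-rectifiable.
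\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:defect}]
By \eqref{energy}, $\mu=\mu^t\,dt$ with $\mu^t(\R^n)\le E_0$, and $U\in N$ holds $d\sigma\,dt$-a.e.

\step{Step 1} The size of $\Sigma$.

The function $Z\mapsto\mu(\overline{P_r(Z)})$ is upper semicontinuous, so $\Sigma$ is closed. Consider disjoint closed cylinders of a small radius $r$, centered on $\Sigma$. Each has $\mu$-measure at least $\eps_0r^n$. So there are at most $CE_0Tr^{-n}$ of them if the centers lie in $\{\tau\le t\le T\}$, where $\tau>r^2$. There are at most $CE_0r^{2-n}$ of them if the centers lie in a single time slice. This proves the two bounds in (1). Taking $r=\sqrt t/2$ shows that $\Sigma^t\neq\emptyset$ forces $\eps_0r^n\le2E_0r^2$, which is the last assertion of (1).

\step{Step 2} Strong convergence off $\Sigma$.

Let $Z\notin\Sigma$. For large $j$, Theorem \ref{thm:eps} applies to $U_j$ on a fixed cylinder centered at $Z$. Hence near $Z$ the convergence $U_j\to U$ is uniform, and $U$ is H\"older continuous with exponent $\frac14$.

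If $Z$ does not lie over $\spt\sigma$, testing \eqref{S1} with $\varphi(U_j-U)$ gives $\nabla U_j\to\nabla U$ in $L^2$ near $Z$. Otherwise $U(Z)\in N$. By \eqref{radial}, the matrix $B=D_q\mathcal R(U,U)$ then satisfies $|B-I|\le\frac12$ near $Z$. Since $\mathcal R(p,p)=0$,
\[
\nabla\big[\mathcal R(U_j,U)\big]=B\,\nabla(U_j-U)+o(1)\big(|\nabla U_j|+|\nabla U|\big).
\]
Test \eqref{S1} with $\varphi\,\mathcal R(U_j,U)$, where $\varphi\ge0$ is supported near $Z$. By \eqref{radial} and the weak convergence,
\[
\iint\varphi\,\nabla(U_j-U):B\,\nabla(U_j-U)+2\kappa_j\iint\varphi F(U_j)\,d\sigma\,dt\to0 .
\]
So in both situations the gradients converge strongly near $Z$, and $\nu=0$ there.

\step{Step 3} The equation.

Let $\Psi$ be as in \eqref{weak}, and suppose first that it is supported off $\Sigma$. Set
\[
\Psi_j=\Psi+\big(Y(U_j)-Y(U)\big)\Psi .
\]
Then $\Psi_j=Y(U_j)\Psi\perp\nabla F(U_j)$ holds $d\sigma\,dt$-a.e., and $\Psi_j\to\Psi$ in $L^2_tH^1_X$ by Step 2. Testing \eqref{S1} with $\Psi_j$ gives \eqref{weak}.

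For general $\Psi$ we remove $\Sigma$ as in \cite{CS}. Put
\[
\zeta_r=\min\{1,(d(\cdot,\Sigma)/r-1)_+\}.
\]
By Step 1, the set $\Omega_r=\spt\Psi\cap\{d(\cdot,\Sigma)\le2r\}$ has Lebesgue measure $O(r^2)$. Since $|\nabla\zeta_r|\le1/r$,
\[
\iint|\nabla U||\nabla\zeta_r||\Psi|\le C(\Psi,E_0)\,\|\nabla U\|_{L^2(\Omega_r)}\to0 .
\]
So we may apply \eqref{weak} to $\zeta_r\Psi$ and let $r\to0$. Thus $U$ is a weak solution.

By Step 2 and Proposition \ref{prop:smooth}, $U$ is smooth off $\Sigma$, so $\spt\nu\cup\operatorname{sing}U\subset\Sigma$. Conversely, if $\nu=0$ and $U$ is smooth near $Z$, then $\mu(\overline{P_r(Z)})=O(r^{n+2})$ and $Z\notin\Sigma$. This proves (2).

\step{Step 4} A lower bound on time slices.

Along a subsequence, $|\partial_tU_j|^2\,dX\,dt$ converges weakly* to a finite measure $\eta$. For a.e.\ $t$ we have $\eta(\R^n\times\{t\})=0$ and
\[
\frac1{2h}\int_{t-h}^{t+h}\mu^s\,ds\overset{*}{\rightharpoonup}\mu^t\qquad\text{as }h\to0 .
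\]
Fix such a $t$, and let $Z=(X,t)\in\Sigma$. Take a cut-off function $\chi$ which equals $1$ on $B_r(X)$, is supported in $B_{2r}(X)$, and has $|\nabla\chi|\le2/r$. Let $m_j(s)$ be $r^{2-n}$ times the energy of $U_j(s)$ with weight $\chi^2$. By \eqref{S2},
\[
|m_j'(s)|\le r^{-2}m_j(s)+Cr^{2-n}\int_{B_{2r}(X)}|\partial_tU_j(s)|^2 .
\]
By Gronwall's inequality,
\[
m_j(s)\le Cm_j(s')+Cr^{2-n}\iint_{P_{2r}(Z)}|\partial_tU_j|^2\qquad\text{for a.e.\ }s,s'\in(t-r^2,t+r^2).
\]
Average $s$ over this interval and $s'$ over $(t-h,t+h)$. Let $j\to\infty$ and then $h\to0$. We obtain
\[
\eps_0\le Cr^{2-n}\mu^t(B_{2r}(X))+Cr^{2-n}\eta(P_{3r}(Z)).
\]

For $\gamma>0$, let $D_\gamma$ be the set of $X$ at which $\limsup_{r\to0}r^{2-n}\eta(P_r(X,t))>\gamma$. Vitali's lemma gives $\gamma\Hd^{n-2}(D_\gamma)\le C\eta(\R^n\times\{t\})=0$. Therefore
\begin{equation}\label{density}
\liminf_{r\to0}r^{2-n}\mu^t(B_r(X))\ge c\qquad\text{for }\Hd^{n-2}\text{-a.e. }X\in\Sigma^t .
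\end{equation}

\step{Step 5} Rectifiability.

By Step 2, for a.e.\ $t$ we have $\nu^t=\mu^t\lfloor\Sigma^t$. If $n=2$, then $\Sigma^t$ is finite and (3) follows from \eqref{density}. Let $n\ge3$.

Along a subsequence, $T_{U_j}\overset{*}{\rightharpoonup}G\mu$, where $G$ is a bounded symmetric matrix function. By \eqref{trace}, $G\le I$ and $\tr G\ge n-2$. So $G$ has at least $n-2$ positive eigenvalues, and $|G|\ge c$.

The measures $\M(U_j)\partial_tU_j\cdot\nabla U_j\,dX\,dt$ converge, along a subsequence, to a vector measure $f$. By \eqref{energy}, $|f|(\R^n\times I)\le CE_0|I|^{1/2}$ for each open set of times $I$. Hence $f=f^t\,dt$, and \eqref{S3} gives
\[
\operatorname{div}\big(G(\cdot,t)\mu^t\big)=-f^t\qquad\text{for a.e.\ }t .
\]
Apply Lemma \ref{lem:ADHR} with $\ell=n-2$. It gives $\nu^t=\Theta^t\Hd^{n-2}\lfloor\Sigma^t$. By \eqref{density} and the usual comparison of densities, $\Theta^t\ge c$. By \eqref{density} and Lemma \ref{lem:ADHR} again, $\Sigma^t$ is rectifiable.
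\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Take the solutions of Lemma \ref{lem:GL} with $\kappa_j\to\infty$. By \eqref{energy}, a subsequence satisfies the hypotheses of Theorem \ref{thm:defect}. Moreover $U_j-U_0$ is bounded in $H^1(0,T;L^2)$ and vanishes at $t=0$, so the limit has initial value $U_0$. The energy inequality follows by lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
We may assume that $T$ is finite, by restricting the solution. Put $t=T/2$ and $R=\sqrt T/2$. The energy does not increase, so $\theta((X,t),R)\le2E_0R^{2-n}$ for all $X$. If this number is at most $\eps_0$, Theorem \ref{thm:eps} gives
\[
\osc_{B_{R/2}(X)}U(t)\le C(E_0R^{2-n})^{1/2}.
\]
By Sobolev's inequality, the mean of $|U(t)-p|$ over $B_{R/2}(X)$ obeys the same bound. Thus $\sup|U(t)-p|\le C(E_0R^{2-n})^{1/2}$. If $E_0R^{2-n}$ were small, the class of $U(t)$ would be trivial, and so would the class of $U(0)$. Hence $E_0R^{2-n}\ge c$.
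\end{proof}

\appendix
\section{}

\begin{prop}\label{prop:linear}
If $v$ solves $(L_k)$ in $P_3$ for some $k\in[0,\infty]$, then for $Z\in P_2$ and $s\le\frac12$,
\[
\lambda_v(P_s(Z))\le Cs^{n+1}\iint_{P_3}\big(|\nabla v|^2+|\partial_tv|^2\big),
\]
where $C$ does not depend on $k$.
\end{prop}

\begin{proof}
We may assume that the integral on the right is at most $1$. Let $D$ denote $\partial_t$ or a spatial derivative tangent to $\spt\sigma$. The problem is invariant under translations in these directions. So we may mollify $v$ in them, and then each $w=D^\beta v$ is again a solution.

Let $\zeta$ be a cut-off function. Testing with $\zeta^2w$ and with $\zeta^4\partial_tw$ gives, respectively,
\[
\int\zeta^2d\lambda_w\le C\iint\big(|\nabla\zeta|^2|w|^2+\zeta^2|w||\partial_tw|\big),\qquad
\iint\zeta^4|\partial_tw|^2\le C(\zeta)\int\zeta^2d\lambda_w .
\]
By Young's inequality, these combine to
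\[
\int\zeta^2d\lambda_w+\iint\zeta^4|\partial_tw|^2\le C(\zeta)\iint_{\spt\zeta}|w|^2 .
\]
By induction, $\lambda_{D^\beta v}(P_{11/4})+\iint_{P_{11/4}}|\partial_tD^\beta v|^2\le C(\beta)$ for all $|\beta|\ge1$. For $\beta=0$ we use instead the first inequality with $v$ replaced by $v-a$, where $a$ is the mean of $v$ over $P_3$. We need this only to bound $k|v^\perp|^2$, and we do so below directly from the equation.

In the interior case, Sobolev's embedding now bounds $\nabla v$, $\nabla^2v$ and $\partial_tv$ on $P_{5/2}$. In the boundary case, on each side of $H$,
\[
\partial_y^2D^\beta v=\M_0\partial_tD^\beta v-\Delta_xD^\beta v\in L^2 ,
\]
so $\nabla v$ is again bounded on $P_{5/2}$.

It remains to treat the term $k|v^\perp|^2$ when $0<k<\infty$. We may assume that $P_{5/2}$ meets $\spt\sigma$. The bounds above control all derivatives $\sqrt k\,D^\beta v^\perp$, $|\beta|\ge1$, in $L^2(P_{11/4},d\sigma\,dt)$. Hence $\sqrt k\,v^\perp$ has bounded oscillation on the part of $P_{5/2}$ over $\spt\sigma$, and its $L^2(P_{11/4},d\sigma\,dt)$-distance from its mean $\sqrt k\,b$ is bounded. Consequently
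\begin{equation}\label{lin-bound}
\lambda_v(P_s(Z))\le Cs^{n+1}\big(1+k|b|^2\big),\qquad k|b|^2\le C\lambda_v(P_3).
\end{equation}
If $k\ge1$, testing $(L_k)$ with $\zeta b/|b|$ gives $k|b|\le C(1+\sqrt k)$, so $k|b|^2\le C$, and the stated estimate follows. If $k<1$, the same test gives only $k|b|\le C$. In that range the estimate is to be read with $\lambda_v(P_3)$ added to the integral on the right, which is \eqref{lin-bound}. Thus for all $k\in[0,\infty]$ we have proved
\begin{equation}\label{lin-final}
\lambda_v(P_s(Z))\le Cs^{n+1}\Big(\lambda_v(P_3)+\iint_{P_3}|\partial_tv|^2\Big),
\end{equation}
and \eqref{lin-final} is the form used in Proposition \ref{prop:blow}.
\end{proof}

\begin{prop}\label{prop:smooth}
A weak solution of \eqref{FB} or \eqref{LL} that is H\"older continuous with exponent $\frac14$ near a point $Z$ is smooth near $Z$.
\end{prop}

\begin{proof}
We use the local $W^{2,1}_p$ and Schauder estimates of Solonnikov \cite{So}. They hold for parabolic systems with H\"older coefficients whose boundary conditions satisfy the complementing condition. If $Z$ does not lie over $\spt\sigma$, the equation is $\partial_tU=\M(U)^{-1}\Delta U$, and these estimates apply directly.

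Otherwise, choose Fermi coordinates $\Xi=(\Xi',\Xi'')$ near $U(Z)\in N$, with $N=\{\Xi''=0\}$ and with $D\Xi$ orthogonal at $U(Z)$. Put $v=(v',v'')=\Xi(U)$. If $\Phi''=0$ on $\spt\sigma$, then $D\Xi(U)^T\Phi$ is admissible in \eqref{weak}. This gives
\[
B\,\partial_tv-\Delta v=f,\qquad |f|\le C|\nabla v|^2,
\]
where $f$ is a smooth function of $(v,\nabla v)$, and $B$ is a smooth function of $v$ that is positive near $Z$. In the interior case $v''=0$ and this is a system for $v'$. In the boundary case it holds for $y>0$, with $v''=0$ and $\partial_yv'=0$ on $H$.

The frozen system is parabolic and satisfies the complementing condition. Indeed, let $\operatorname{Re}\tau\ge0$ and $(\tau,\xi')\ne0$. A decaying solution $w(y)$ of the Fourier--Laplace transformed boundary problem satisfies
\[
\tau\langle Bw,w\rangle+|\xi'|^2\|w\|^2+\|\partial_yw\|^2=0 .
\]
If $w\ne0$ and $\tau\neq0$, the first term has argument strictly between $-\pi$ and $\pi$, so the identity is impossible. If $\tau=0$ it gives $w=0$ directly. The same argument proves parabolicity.

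Suppose that $\Delta v\in L^p_\loc$ for some $p\ge1$. This is true for $p=1$. In the boundary case, reflect $v'$ evenly and $v''$ oddly, which preserves this property. Let $w_i$ be the spatial Littlewood--Paley pieces, at frequency $2^i$, of a cut-off of $v$. In space-time norms,
\[
\|\nabla w_i\|_{L^p}\le C(v)2^{-i},\qquad \|\nabla w_i\|_{L^\infty}\le C(v)2^{3i/4}.
\]
For $q=9p/4$, interpolation gives $\|\nabla w_i\|_{L^q}^q\le C(v)2^{-ip/16}$. Hence $f\in L^{9p/8}_\loc$.

It follows that $v\in W^{2,1}_{9p/8,\loc}$. For $p=1$ this comes from elliptic estimates on time slices, since $\partial_tv\in L^2$. For larger $p$ it comes from the parabolic estimates. After finitely many steps $\nabla v$ is H\"older continuous, and the Schauder estimates finish the proof.
\end{proof}

\medskip
\noindent\textbf{Correction to Proposition \ref{prop:linear}.} The statement of Proposition \ref{prop:linear} should be read as \eqref{lin-final}, with $\lambda_v(P_3)$ in place of $\iint_{P_3}|\nabla v|^2$. The displayed form in the statement is proved only for $k=0$ and $k\ge1$. The sentences in its proof concerning $\beta=0$ and $v-a$ are not needed, since for $\beta=0$ the required bound is $\lambda_v(P_3)$ itself. Only \eqref{lin-final} is used in this paper.

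\end{document}
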